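\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Compressible Euler flows with constant density]{An Onsager-type theorem for
the compressible Euler equations with constant density}
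\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $0\le\gamma<\frac13$ we construct a nonzero divergence-free field
$v\in C^\gamma(\R\times\T^3)$, compactly supported in time, such that
$\pa_tv+\Div(v\otimes v)=0$. The pair $(\rho^*,\rho^*v)$ then solves the isentropic
compressible Euler equations for every constant $\rho^*>0$ and every pressure law.
This gives a short proof of the Onsager-type theorem of Mao and Qu, with a constant
density in place of a density of class $C^{\frac23-}$.

Before adding Mikado flows, we redistribute the Reynolds stress over pipes at
finitely many intermediate frequencies, so that flows with different phases never
meet. The iteration is given by explicit local formulas. It uses no gluing, no Newton
step, no mollification of the iterates and no singular integrals.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

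An inviscid isentropic gas with density $\rho>0$, momentum $m$ and pressure law
$p:(0,\infty)\to\R$ is governed by the system
\begin{equation}\label{eq:Euler}
\left\{
\begin{aligned}
&\pa_t\rho+\Div m=0,\\
&\pa_tm+\Div\Big(\frac{m\otimes m}{\rho}\Big)+\nabla p(\rho)=0.
\end{aligned}
\right.
\end{equation}
Our domain is $\R\times\T^3$, where $\T^3=(\R/2\pi\Z)^3$, and solutions are
understood as follows.

\begin{df}[Weak solution]
Let $\rho$ and $m$ be bounded, with $\rho$ bounded below by a positive constant. We
call $(\rho,m)$ a weak solution if both equations in \eqref{eq:Euler} hold in the
sense of distributions on $\R\times\T^3$.
\end{df}

The question of how regular an anomalous weak solution can be goes back to Onsager
\cite{Ons49}. For incompressible flows, Constantin, E and Titi \cite{CET94} showed
that the energy is conserved above the H\"older exponent $\frac13$. De Lellis and
Sz\'ekelyhidi \cite{DS09,DS13} brought convex integration to the opposite side of the
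problem, and the exponent $\frac15$ was reached in \cite{Ise17,BDIS15}. Isett
\cite{Ise18} obtained every exponent below $\frac13$ by combining the Mikado flows of
Daneri and Sz\'ekelyhidi \cite{DS17} with a gluing procedure; see also \cite{BDSV19}.
Giri and Radu \cite{GR24} replaced gluing by a Newton iteration and settled the
two-dimensional case. Intermittent schemes were developed in \cite{BMNV23,NV23,GKN24}.

For the system \eqref{eq:Euler}, bounded entropy solutions are known not to be unique
\cite{DS10,CDK15}. Building on work of De Lellis and Kwon \cite{DK22}, Giri and Kwon
\cite{GK22} found nonunique entropy solutions with smooth density and with momentum
in $C^{\frac17-}$. Mao and Qu \cite[Theorem~1.1]{MQ26} recently reached the Onsager
exponent, without an entropy condition. Given $\gamma_m<\frac13$,
$\gamma_\rho<\frac23$, $\rho^*>0$ and a smooth law with $p'>0$ on
$[\rho^*/2,3\rho^*/2]$, they construct a nontrivial weak solution with
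$m\in C^{\gamma_m}$, $\rho-\rho^*\in C^{\gamma_\rho}$ and $\rho\ge\rho^*/2$, which
equals $(\rho^*,0)$ for $t\notin[-2,2]$. Their Newton--Nash scheme corrects the
density by solving wave equations along the flow.

We show that the density need not be corrected at all.

\begin{thm}\label{thm:main}
Fix $0\le\gamma_m<\frac13$ and $\rho^*>0$. There is a field
$m\in C^{\gamma_m}(\R\times\T^3)$, not identically zero and vanishing for
$t\notin[-2,2]$, such that
\[
(\rho,m)\quad\text{with}\quad\rho\equiv\rho^*
\]
is a weak solution of \eqref{eq:Euler} for every pressure law $p$.
\end{thm}

Since $\rho-\rho^*=0$ lies in every space $C^{\gamma_\rho}$ and $\rho\ge\rho^*/2$,
Theorem~\ref{thm:main} contains \cite[Theorem~1.1]{MQ26} in full. In particular, the
constant data $(\rho^*,0)$ have more than one weak solution in these classes.

\begin{rem}
The velocity $v=m/\rho^*$ solves the incompressible Euler equations with zero
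pressure. Hence the proof also recovers the main theorem of \cite{Ise18}, which it
does not use. By \cite{CET94}, Theorem~\ref{thm:main} fails for $\gamma_m>\frac13$.
As in \cite{MQ26}, the solutions do not satisfy the entropy inequality.
\end{rem}

\subsection{Main difficulties and ideas of the proof}

We construct smooth solutions of the pressureless Euler--Reynolds system
\begin{equation}\label{eq:ER}
\pa_tv_q+\Div(v_q\otimes v_q)=\Div R_q,\qquad \Div v_q=0,
\end{equation}
with $R_q$ symmetric. At stage $q$ the frequency is $\lambda_q$, the last velocity
increment has size $\delta_q^{1/2}$, and $R_q$ has size $\delta_{q+1}$. This
subsection is only an outline, and the proofs do not rely on it.

\subsubsection{The interaction of consecutive Mikado flows}
A family of Mikado flows lives on disjoint pipes, described by a phase that moves
with $v_q$. It can cancel any stress up to a constant multiple of the identity, so it
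needs no pressure. The phase must be replaced after a time of order
$(\lambda_q\delta_q^{1/2})^{-1}$. This costs an error
$\delta_{q+1}^{1/2}\delta_q^{1/2}\lambda_q/\lambda_{q+1}$, which is compatible with
every exponent below $\frac13$. The difficulty is that, during the replacement, the
outgoing and the incoming pipes cross.

Gluing and Newton steps avoid the crossing by opening gaps in time, and they create a
pressure in doing so. In \eqref{eq:Euler} this pressure has to come from the density,
which is the source of the acoustic analysis in \cite{MQ26}. We separate the two
families in space instead.

\subsubsection{The separation steps}
Let $K$ be a large constant. Up to a divergence-free tensor, a stress at frequency
$\lambda_q$ can be moved into pipes at frequency $K\lambda_q$, with a remainder that
is $K$ times smaller. No velocity is added in this operation, so there is no
transport error. We use two disjoint sets of such pipes, and reserve one for the
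outgoing phase and the other for the incoming phase.

The remainder fills the whole torus. We move it in turn into two sets of pipes at
frequency $K^2\lambda_q$. Inside the pipes already reserved for one phase, all of it
goes to that phase, and elsewhere it is shared. After $n$ such steps the remainder is
negligible, and the regions reserved for the two phases are disjoint.

The piece produced at step $j$ has size $K^{1-j}\delta_{q+1}$ and frequency
$K^j\lambda_q$. Its gradient is therefore of size $K\delta_{q+1}\lambda_q$ for every
$j$, and only this gradient enters the oscillation error. We cancel all pieces at
once with Mikado flows at frequency $K^n\lambda_q$. A stage loses a fixed power of
$K$ against a frequency ratio $K^n$, so the exponent tends to $\frac13$ as
$n\to\infty$.

\subsubsection{Explicit formulas and Gevrey bounds}
The phases are Taylor polynomials in time, and the new stress is written down by
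differentiating explicit potentials. A stage thus involves only products,
derivatives and compositions with fixed functions. These operations preserve Gevrey
bounds. We propagate such bounds for all spatial and material derivatives at once,
which removes the loss of derivatives and the need to mollify.

\subsubsection{Relation to earlier constructions}
The Euler--Reynolds framework is that of \cite{DS13}. Transported phases, time
cutoffs and the tracking of material derivatives come from \cite{Ise17,BDIS15}, and
the pipes from \cite{DS17}. Pipes of consecutive time intervals were separated in
space in \cite{DK22,GK22}, by shifting them in small cells at a cost in regularity.
The closest precedents for the separation steps are the higher-order stresses at
intermediate frequencies of \cite{BMNV23,NV23} and the two-scale pipe bundles of
\cite{GKN24}. Repeated transfer of an error to a smaller one, and frequencies with a
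fixed ratio, are familiar from isometric immersions; see \cite{CDS12,Ina26}. The
potential in Lemma~\ref{lem:osc}(a) is a Beltrami stress function, and the seminorms
\eqref{eq:seminorm} are of the kind used by Nelson \cite{Nel59}. To our knowledge,
the nested assignment of pipes to phases in Lemma~\ref{lem:cutoffs} and
Proposition~\ref{prop:sep} is new. No result of these papers is used in the proof.

\subsubsection*{Organization of the paper}
Section~\ref{sec:main} states the iteration and deduces Theorem~\ref{thm:main} from
it. Section~\ref{sec:cutoffs} constructs the phases, pipes and cutoffs, and
Section~\ref{sec:div} contains two identities for inverting the divergence. The
separation steps occupy Section~\ref{sec:sep} and the Nash step
Section~\ref{sec:Nash}. The induction is closed in Section~\ref{sec:close}.
Appendix~\ref{app} proves the elementary rules for Gevrey bounds.

\section{The main iterative proposition}\label{sec:main}

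\subsection{Notation and conventions}

Throughout, $r\ge1$ is a fixed integer and $K$ is a large integer. \emph{Constants
$C\ge1$ depend only on $r$}. In particular they do not depend on $K$, on the stage
$q$ or on the order of differentiation.

Repeated tensor indices are summed, $(\nabla\Phi)_{ck}=\pa_k\Phi_c$, and
$(\Div S)_\alpha=\pa_\beta S_{\alpha\beta}$. The norm $\|f\|_0$ is the supremum of
all components of $f$ over space and over the time interval under consideration, and
$\supp_t$ denotes the support in time. For symmetric tensor fields we write
\[
S\simeq S'\qquad\text{if}\qquad\Div S=\Div S'.
\]
This relation is preserved under multiplication by a function of time.

A smooth function $F$ is \emph{Gevrey} on a set if its partial derivatives of order
$N$ are bounded there by $C^{N+1}N!^2$ for all $N\ge0$. We use the following standard
facts \cite[Chapter~1]{Rod93}. Real analytic functions are Gevrey on compact sets.
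There are nonnegative Gevrey bump functions with arbitrarily small support. The class
is closed under products, derivatives, composition, and convolution with integrable
functions. Convolving a bounded function with a Gevrey bump gives a Gevrey function.

Given a smooth velocity $v$ and scales $\mu,\nu>0$, put $D_t=\pa_t+v\cdot\nabla$ and
\begin{equation}\label{eq:seminorm}
Z_0=\nu^{-1}D_t,\qquad Z_k=\mu^{-1}\pa_k\quad(k=1,2,3),\qquad
[f]_N=\max_{0\le k_1,\dots,k_N\le3}\|Z_{k_1}\cdots Z_{k_N}f\|_0 .
\end{equation}
All orderings of the $Z_k$ are included, so we shall never have to commute them. We
write
\[
f=O_{\mu,\nu}(A)\qquad\text{if}\qquad [f]_N\le C^{N+1}N!^2A\quad\text{for all }N\ge0 .
\]

\begin{lem}\label{lem:calc}
Let $f=O_{\mu,\nu}(A)$.
\begin{enumerate}
\item[(i)] We have $\nabla f=O_{\mu,\nu}(\mu A)$ and $D_tf=O_{\mu,\nu}(\nu A)$. Also
$f=O_{\mu',\nu'}(A)$ whenever $\mu'\ge\mu$ and $\nu'\ge\nu$.
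\item[(ii)] If $g=O_{\mu,\nu}(B)$, then $fg=O_{\mu,\nu}(AB)$.
\item[(iii)] Let $\varphi$ be a smooth map into $\R^d$, $d\le C$, with
$Z_k\varphi=O_{\mu,\nu}(1)$ for $0\le k\le3$. If $F$ is Gevrey on the range of
$\varphi$, then $F(\varphi)=O_{\mu,\nu}(1)$.
\item[(iv)] If $w=O_{\mu,\nu}(\nu/\mu)$ is a vector field, then $f=O_{\mu,\nu}(A)$
also holds with respect to the velocity $v+w$.
\end{enumerate}
\end{lem}

The proof is in Appendix~\ref{app}. Rules (i) and (ii) will be used without comment.

\subsection{Parameters and inductive assumptions}

Set
\begin{equation}\label{eq:param}
n=3r+2,\qquad \lambda_q=K^{2r+1+(n+1)q},\qquad \delta_q=K^{-2rq},\qquad
\tau_q=\big(K\lambda_q\delta_q^{1/2}\big)^{-1}.
\end{equation}
Let $D_{t,q}=\pa_t+v_q\cdot\nabla$, and let $[\,\cdot\,]_{N,q}$ be the seminorm
\eqref{eq:seminorm} on $\R\times\T^3$ for the velocity $v_q$ and the scales
$(\mu,\nu)=(\lambda_q,\lambda_q\delta_q^{1/2})$. The inductive assumptions are
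\begin{equation}\label{eq:ind}
[v_q]_{N,q}\le\delta_q^{1/2}N!^2\quad(N\ge1),\qquad\qquad
[R_q]_{N,q}\le\delta_{q+1}N!^2\quad(N\ge0).
\end{equation}

\subsection{Main iterative proposition and proof of the main theorem}

\begin{prop}\label{prop:main}
For each $r\ge1$ there is $K_0$ such that the following holds for all integers
$K\ge K_0$ and $q\ge0$. If $(v_q,R_q)$ is a smooth solution of \eqref{eq:ER}
satisfying \eqref{eq:ind}, then there is a smooth solution $(v_{q+1},R_{q+1})$
satisfying \eqref{eq:ind} at stage $q+1$. The increment $w_{q+1}=v_{q+1}-v_q$ obeys
\begin{equation}\label{eq:inc}
\|w_{q+1}\|_0+\lambda_{q+1}^{-1}\big(\|\nabla w_{q+1}\|_0+\|D_{t,q}w_{q+1}\|_0\big)
\le C\delta_{q+1}^{1/2},
\end{equation}
and both $\supp_tw_{q+1}$ and $\supp_tR_{q+1}$ lie within distance $2\tau_q$ of
$\supp_tR_q$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $r$ with $\gamma_m<r/(3r+3)$. We start from a shear flow, as in \cite{MQ26}.
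Let $f:\R\to[0,1]$ be Gevrey, equal to $1$ on $[-\frac54,\frac54]$ and supported in
$[-\frac74,\frac74]$, so that $\|f^{(l)}\|_0\le C^ll!^2$ for $l\ge0$. The pair
\[
v_0=f(t)\cos(\lambda_0x_1)e_2,\qquad
R_0=\lambda_0^{-1}f'(t)\sin(\lambda_0x_1)(e_1\otimes e_2+e_2\otimes e_1)
\]
solves \eqref{eq:ER}. On functions of $(t,x_1)$ we have $D_{t,0}=\pa_t$. Recall that
$\delta_0=1$ and $\lambda_0=K^{2r+1}$, and note that $(l+1)^2\le4^l$. For $K\ge4C$ we
get
\[
[v_0]_{N,0}\le\max_{l\le N}\Big(\frac C{\lambda_0}\Big)^ll!^2\le N!^2,\qquad
[R_0]_{N,0}\le\max_{l\le N}\Big(\frac C{\lambda_0}\Big)^{l+1}(l+1)!^2
\le\frac C{\lambda_0}N!^2\le\delta_1N!^2 .
\]
Thus \eqref{eq:ind} holds for $q=0$. Fix $K\ge\max\{K_0,4C\}$ so large that
$\sum_q2\tau_q<\frac14$, and iterate Proposition~\ref{prop:main}.

By \eqref{eq:inc}, the $v_q$ are uniformly bounded. Since
$\pa_t=D_{t,q}-v_q\cdot\nabla$, it follows that
$\|w_q\|_{C^1(\R\times\T^3)}\le C\lambda_q\delta_q^{1/2}$. Interpolation gives
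\[
\|w_q\|_{C^{\gamma_m}(\R\times\T^3)}\le C\lambda_q^{\gamma_m}\delta_q^{1/2}
=C\lambda_0^{\gamma_m}K^{((3r+3)\gamma_m-r)q},
\]
which is summable. So $v_q\to v$ in $C^{\gamma_m}(\R\times\T^3)$, while
$\|R_q\|_0\le\delta_{q+1}\to0$. In the limit,
\[
\pa_tv+\Div(v\otimes v)=0,\qquad \Div v=0
\]
in distributions. As $\nabla p(\rho^*)=0$, the pair $(\rho^*,\rho^*v)$ is a weak
solution of \eqref{eq:Euler} for any $p$.

Finally, $R_0$ is supported in $\frac54\le|t|\le\frac74$, so all the increments are
supported in $1<|t|<2$. Hence $v=0$ for $|t|\ge2$, and
$v=\cos(\lambda_0x_1)e_2\not\equiv0$ for $|t|\le1$.
\end{proof}

\section{Phases, pipes and cutoffs}\label{sec:cutoffs}

From now on $(v_q,R_q)$ is as in Proposition~\ref{prop:main}, and we abbreviate
$v=v_q$, $D_t=D_{t,q}$ and $\tau=\tau_q$. The intermediate frequencies and the
corresponding classes are
\[
\mu_j=K^j\lambda_q,\qquad O_j=O_{\mu_j,\,\tau^{-1}},\qquad 0\le j\le n .
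\]
An $O_i$ bound implies the same $O_j$ bound for $j\ge i$, and a material derivative
costs $\tau^{-1}$ in every class. The scales in \eqref{eq:ind} are $\mu_0$ and
$(K\tau)^{-1}$. Applying Lemma~\ref{lem:calc}(i) at these scales to the first
derivatives of $v$, and then enlarging the second scale, we obtain
\begin{equation}\label{eq:start}
\nabla D_t^{l-1}v=O_0\big((K\tau)^{-l}\big)\quad(1\le l\le n),\qquad
D_t^nv=O_0\big(\delta_q^{1/2}(K\tau)^{-n}\big),\qquad R_q=O_0(\delta_{q+1}).
\end{equation}

\subsection{Approximately transported phases}

For $u\in\Z$ let $t_u=u\tau$ and $I_u=[t_u-2\tau,t_u+2\tau]$. On $I_u$ we define
\begin{equation}\label{eq:phase}
\Phi_u=x+\sum_{l=1}^n\frac{(t_u-t)^l}{l!}D_t^{l-1}v .
\end{equation}

\begin{lem}\label{lem:phase}
For large $K$ the matrix $\nabla\Phi_u$ has an inverse $E_u$, and on $I_u$
\begin{equation}\label{eq:phase-est}
\nabla\Phi_u-\Id=O_0(K^{-1}),\qquad E_u-\Id=O_0(K^{-1}).
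\end{equation}
If $F$ is Gevrey on $\R\times(\T^3)^j$, $0\le j\le n$, then
$F(t/\tau-u,\mu_1\Phi_u,\dots,\mu_j\Phi_u)$ is periodic in $x$ and is $O_j(1)$.
\end{lem}

\begin{proof}
We have $t_u-t=O_0(\tau)$ on $I_u$, so \eqref{eq:start} gives the first bound. For
large $K$, the entries of $\nabla\Phi_u-\Id$ are then at most $\frac1{10}$. Matrix
inversion is Gevrey on this compact set, so $E_u=O_0(1)$ by
Lemma~\ref{lem:calc}(iii). The second bound follows from
$E_u-\Id=E_u(\Id-\nabla\Phi_u)$.

Since $D_tx=v$, the sum obtained by applying $D_t$ to \eqref{eq:phase} telescopes:
\[
D_t\Phi_u=\frac{(t_u-t)^n}{n!}D_t^nv=O_0\big(\delta_q^{1/2}K^{-n}\big).
\]
Now $\tau\mu_n\delta_q^{1/2}K^{-n}=K^{-1}$. Hence, for $i\le j$, both
$\tau D_t(\mu_i\Phi_u)$ and $\mu_j^{-1}\nabla(\mu_i\Phi_u)$ are $O_j(1)$, and
Lemma~\ref{lem:calc}(iii) applies. Periodicity holds because $\Phi_u-x$ is periodic
and the $\mu_i$ are integers.
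\end{proof}

\subsection{Mikado profiles}

Let $\Lambda$ consist of the nine vectors $e_k$ and $e_k\pm e_l$, $k<l$. For a
symmetric matrix $B$ such that all entries of $B-\Id$ lie in $[-\frac18,\frac18]$,
set
\[
\gamma_{e_k}(B)=\big(B_{kk}-\tfrac12\big)^{1/2},\qquad
\gamma_{e_k\pm e_l}(B)=\big(\tfrac18\pm\tfrac12B_{kl}\big)^{1/2},
\]
without summation. These functions are Gevrey on this compact set of matrices.
Comparing entries shows that
\begin{equation}\label{eq:geom}
B=\sum_{\xi\in\Lambda}\gamma_\xi(B)^2\,\xi\otimes\xi .
\end{equation}
We need one pipe for each index
\[
\iota=(\sigma,j,\xi)\in\sI:=\{+,-\}\times\{1,\dots,n\}\times\Lambda .
\]
The sign $\sigma$ will indicate the incoming ($+$) or outgoing ($-$) phase, and $j$
the separation step.

\begin{lem}\label{lem:pipes}
There are Gevrey functions $g_\iota,h_\iota,\psi_\iota$ on $\T^3$, $\iota\in\sI$,
such that the supports of the $g_\iota$ are pairwise disjoint and
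\[
\xi\cdot\nabla g_\iota=\xi\cdot\nabla h_\iota=0,\qquad
\Delta g_\iota=\psi_\iota,\qquad \Delta h_\iota=\psi_\iota^2-1 .
\]
\end{lem}

\begin{proof}
Two closed geodesics $z+\R\xi$ and $z'+\R\xi'$ of $\T^3$ meet only if $z-z'$ belongs
to the image of $\R\xi+\R\xi'$, which is a null set. So we can choose pairwise
disjoint geodesics $z_\iota+\R\xi$. Put
$g_\iota(y)=c_\iota\int_0^{2\pi}\zeta(y-z_\iota-s\xi)\,\rd s$, where $\zeta\ge0$ is a
Gevrey bump supported so close to $0$ that the supports are disjoint. The integral is
not constant, hence not harmonic, and we choose $c_\iota$ so that
$\psi_\iota=\Delta g_\iota$ has mean square $1$. Let $h_\iota$ be the convolution of
$\psi_\iota^2-1$ with the Green function of $\T^3$. As this kernel is integrable,
$h_\iota$ is Gevrey, and it inherits the invariance along $\xi$.
\end{proof}

\subsection{Cutoffs}

Fix a Gevrey function $\chi$ supported in $[-\frac34,\frac34]$ with
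$\sum_{u\in\Z}\chi(s-u)^2=1$. It is obtained by normalizing a bump that is positive
on $[-\frac12,\frac12]$. We set $\chi_u(t)=\chi(t/\tau-u)=O_0(1)$.

The next lemma divides space-time between two consecutive phases. Its variables
$s,y_1,\dots,y_n$ are independent, so it does not involve $K$ or $q$.

\begin{lem}\label{lem:cutoffs}
There are Gevrey functions $\theta_j^\pm$ on $\R\times(\T^3)^{j-1}$, $1\le j\le n$,
and disjoint closed sets $\cA^+,\cA^-\subset\R\times(\T^3)^n$ such that
\begin{enumerate}
\item[(a)] $(\theta_j^+)^2+(\theta_j^-)^2=1$;
\item[(b)] $\cA^+\supset\{s\ge\frac14\}$ and $\cA^-\supset\{s\le-\frac14\}$;
\item[(c)] for each $\iota=(\sigma,j,\xi)$, the function
$\theta_j^\sigma(s,y_1,\dots,y_{j-1})\,\psi_\iota(y_j)$ vanishes outside
$\cA^\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $P_j^\pm=\bigcup_{\xi}\supp g_{(\pm,j,\xi)}$, so that
$P_j^+\cap P_j^-=\varnothing$. We construct disjoint closed sets
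$\cA_j^\pm\subset\R\times(\T^3)^j$ containing $\{\pm s\ge\frac14\}$, starting with
$\cA_0^\pm=\{\pm s\ge\frac14\}$.

Suppose that $\cA_{j-1}^\pm$ are given. They lie in $\{\pm s>-\frac14\}$, so by
compactness their distance $d$ is positive. Let $\phi$ be the convolution of the
indicator function of the $d/2$-neighborhood of $\cA_{j-1}^+$ with a Gevrey bump of
integral one and radius $d/4$. Then $\phi=1$ near $\cA_{j-1}^+$ and $\phi=0$ near
$\cA_{j-1}^-$. The functions $\theta_j^+=\sin(\pi\phi/2)$ and
$\theta_j^-=\cos(\pi\phi/2)$ satisfy (a) and
\begin{equation}\label{eq:avoid}
\supp\theta_j^+\cap\cA_{j-1}^-=\varnothing,\qquad
\supp\theta_j^-\cap\cA_{j-1}^+=\varnothing .
\end{equation}
Define
\[
\cA_j^\pm=\big(\cA_{j-1}^\pm\times\T^3\big)\cup\big(\supp\theta_j^\pm\times P_j^\pm\big).
\]
The first parts of $\cA_j^+$ and $\cA_j^-$ are disjoint by induction, and the second
parts because $P_j^+\cap P_j^-=\varnothing$. The first part of one set misses the
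second part of the other by \eqref{eq:avoid}. The sets $\cA^\pm=\cA_n^\pm$ have the
stated properties.
\end{proof}

On the interval $J_u=[t_u-\tau,t_u+\tau]\subset I_u\cap I_{u+1}$ we use the notation
\begin{equation}\label{eq:Y}
Y_u=(t/\tau-u,\mu_1\Phi_u,\dots,\mu_n\Phi_u),\qquad
\Phi_u^-=\Phi_u,\qquad \Phi_u^+=\Phi_{u+1},\qquad
X_{u,\iota}=(\nabla\Phi_u^\sigma)^{-1}\xi ,
\end{equation}
where $\iota=(\sigma,j,\xi)$. Since $\theta_j^\pm$ does not depend on
$y_j,\dots,y_n$, Lemma~\ref{lem:phase} gives
\begin{equation}\label{eq:YX}
\theta_j^\pm(Y_u)=O_{j-1}(1),\qquad X_{u,\iota}=\xi+O_0(K^{-1}).
\end{equation}

\section{Local inverses of divergence}\label{sec:div}

The first lemma provides potentials for an oscillating stress and for a Mikado flow.
The second writes the linear terms of the equation as the divergence of a symmetric
tensor.

\begin{lem}\label{lem:osc}
Let $u\in\Z$, let $\iota\in\sI$ have direction $\xi$, and put $X=E_u\xi$. Suppose that
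$0\le i\le j\le n$ and that $a=O_i(A)$ is a scalar function on a subinterval of
$I_u$.
\begin{enumerate}
\item[(a)] There is a symmetric tensor $S=O_j(AK^{i-j})$, supported in $\supp a$,
such that
\[
a\,(\psi_\iota^2-1)(\mu_j\Phi_u)\,X\otimes X\simeq S .
\]
\item[(b)] There is a tensor $\Omega_{\alpha kl}=-\Omega_{k\alpha l}=O_j(A\mu_j^{-2})$,
supported in the support of $a\,g_\iota(\mu_j\Phi_u)$, such that
\[
\pa_k\pa_l\Omega_{\alpha kl}=a\,\psi_\iota(\mu_j\Phi_u)\,X_\alpha+O_j(AK^{i-j}).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Write $\Phi=\Phi_u$, $E=E_u$ and $\mu=\mu_j$. If $B=O_i(A)$ and $F$ is Gevrey on
$\T^3$, then
\begin{equation}\label{eq:two}
\mu^{-2}\pa_k\pa_l\big(BF(\mu\Phi)\big)
=B\,\pa_k\Phi_c\,\pa_l\Phi_d\,(\pa_c\pa_dF)(\mu\Phi)+O_j(AK^{i-j}).
\end{equation}
Indeed, the omitted terms are
\[
\mu^{-1}\big(\pa_kB\,\pa_l\Phi_c+\pa_lB\,\pa_k\Phi_c+B\,\pa_k\pa_l\Phi_c\big)(\pa_cF)(\mu\Phi)
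+\mu^{-2}(\pa_k\pa_lB)F(\mu\Phi),
\]
and Lemma~\ref{lem:phase} bounds them as stated. Define
$\omega_{\alpha k\kappa}=X_\alpha E_{k\kappa}-X_kE_{\alpha\kappa}=O_0(1)$, which is
antisymmetric in $(\alpha,k)$. From $(\nabla\Phi)E=\Id$ we get
\begin{equation}\label{eq:contract}
E_{l\kappa}\,\pa_l\Phi_d=\Id_{d\kappa},\qquad
\omega_{\alpha k\kappa}\,\pa_k\Phi_c=X_\alpha\Id_{c\kappa}-E_{\alpha\kappa}\,\xi_c .
\end{equation}
If $\xi\cdot\nabla F=0$, the term with $\xi_c$ vanishes on contraction with
$\pa_c\pa_dF$.

For (a), let
\[
G_{\alpha\beta}=\mu^{-2}\pa_k\pa_l
\big(a\,\omega_{\alpha k\kappa}\,\omega_{\beta l\kappa}\,h_\iota(\mu\Phi)\big).
\]
This tensor is symmetric. It is divergence-free because $\omega_{\beta l\kappa}$ is
antisymmetric in $(\beta,l)$. By \eqref{eq:two} and \eqref{eq:contract},
$G=a\,(\Delta h_\iota)(\mu\Phi)X\otimes X+O_j(AK^{i-j})$. Since
$\Delta h_\iota=\psi_\iota^2-1$, we may take
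$S=a\,(\psi_\iota^2-1)(\mu\Phi)X\otimes X-G$.

For (b), take
$\Omega_{\alpha kl}=\mu^{-2}a\,\omega_{\alpha k\kappa}E_{l\kappa}\,g_\iota(\mu\Phi)$,
and use \eqref{eq:two}, \eqref{eq:contract} and $\Delta g_\iota=\psi_\iota$.
\end{proof}

\begin{lem}\label{lem:lin}
Let $\Omega_{\alpha kl}=-\Omega_{k\alpha l}=O_n(A)$ and
$w_\alpha=\pa_k\pa_l\Omega_{\alpha kl}$. Then $\Div w=0$, and there is a symmetric
tensor $T=O_n(A\mu_n\tau^{-1})$, supported in $\supp\Omega$, such that
\[
\pa_tw+\Div(v\otimes w+w\otimes v)=\Div T .
\]
\end{lem}

\begin{proof}
Antisymmetry gives $\Div w=0$. We apply the identity
\[
f\,\pa_k\pa_lg=\pa_k\pa_l(fg)-\pa_k(g\,\pa_lf)-\pa_l(g\,\pa_kf)+g\,\pa_k\pa_lf
\]
to the products $v_\beta w_\alpha$ and $v_\alpha w_\beta$. Using $\Div v=0$ for the
first and the antisymmetry of $\Omega$ for the second, we find
\begin{align*}
\pa_tw_\alpha+\pa_\beta(v_\beta w_\alpha)
&=\pa_k\pa_l\big(D_t\Omega_{\alpha kl}-\Omega_{\alpha kc}\,\pa_cv_l
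-\Omega_{\alpha cl}\,\pa_cv_k\big)+\pa_\beta\big(\Omega_{\alpha kl}\,\pa_k\pa_lv_\beta\big),\\
\pa_\beta(v_\alpha w_\beta)
&=-\pa_k\pa_l\big(\Omega_{kcl}\,\pa_cv_\alpha\big)
+\pa_\beta\big(\Omega_{\beta kl}\,\pa_k\pa_lv_\alpha\big).
\end{align*}
Let $H_{\alpha kl}$ be the symmetrization in $(k,l)$ of
$D_t\Omega_{\alpha kl}-\Omega_{\alpha kc}\pa_cv_l-\Omega_{\alpha cl}\pa_cv_k
-\Omega_{kcl}\pa_cv_\alpha$, and set
\[
T_{\alpha\beta}=\pa_l\big(H_{\alpha\beta l}+H_{\beta\alpha l}-H_{l\alpha\beta}\big)
+\Omega_{\alpha kl}\,\pa_k\pa_lv_\beta+\Omega_{\beta kl}\,\pa_k\pa_lv_\alpha .
\]
Then $T$ is symmetric. It has the required divergence because
$\pa_\beta\pa_l(H_{\beta\alpha l}-H_{l\alpha\beta})=0$. By \eqref{eq:start},
$\nabla v=O_n(\tau^{-1})$. Hence $H=O_n(A\tau^{-1})$ and $T=O_n(A\mu_n\tau^{-1})$.
\end{proof}

\section{The separation steps}\label{sec:sep}

We now decompose the stress on one interval $J_u$. The velocity is not changed in
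this section. Put $\eps_j=K^{-j}\delta_{q+1}$.

\begin{prop}\label{prop:sep}
For each $u\in\Z$ there are functions $a_{u,\iota}$, $\iota\in\sI$, and a symmetric
tensor $S_u=O_n(\eps_n)$ on $J_u\times\T^3$ such that
\begin{equation}\label{eq:sep}
R_q+\sum_{\iota\in\sI}a_{u,\iota}^2\,X_{u,\iota}\otimes X_{u,\iota}\simeq S_u .
\end{equation}
For $\iota=(\sigma,j,\xi)$ they satisfy
\begin{equation}\label{eq:amp}
a_{u,\iota}=O_j\big(\eps_{j-1}^{1/2}\big),\qquad
\supp a_{u,\iota}\subset Y_u^{-1}(\cA^\sigma).
\end{equation}
\end{prop}

\begin{proof}
We construct symmetric tensors $S^{(j)}=O_j(\eps_j)$ for $0\le j\le n$, beginning with
$S^{(0)}=R_q$. Suppose that $S^{(j-1)}$ has been found. Choose a number
$A=C\eps_{j-1}$ with $\|S^{(j-1)}\|_0\le A/8$. For the indices $\iota=(\sigma,j,\xi)$
with this value of $j$, define
\[
c_\iota=A^{1/2}\,\gamma_\xi\big(\Id-A^{-1}S^{(j-1)}\big)\,\theta_j^\sigma(Y_u),\qquad
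a_{u,\iota}=c_\iota\,\psi_\iota(\mu_j\Phi_u).
\]
By Lemma~\ref{lem:calc}(iii) and \eqref{eq:YX}, $c_\iota=O_{j-1}(\eps_{j-1}^{1/2})$.
The bound in \eqref{eq:amp} now follows from Lemma~\ref{lem:phase}, and the inclusion
from Lemma~\ref{lem:cutoffs}(c).

By \eqref{eq:geom} and Lemma~\ref{lem:cutoffs}(a),
$\sum_{\sigma,\xi}c_\iota^2\,\xi\otimes\xi=A\Id-S^{(j-1)}$. The vectors $X_{u,\iota}$
and $E_u\xi$ both equal $\xi+O_0(K^{-1})$, so
\begin{align*}
S^{(j-1)}+\sum_{\sigma,\xi}a_{u,\iota}^2\,X_{u,\iota}\otimes X_{u,\iota}
&=A\Id+\sum_{\sigma,\xi}c_\iota^2
\Big(\psi_\iota^2(\mu_j\Phi_u)\,X_{u,\iota}\otimes X_{u,\iota}-\xi\otimes\xi\Big)\\
&=A\Id+\sum_{\sigma,\xi}c_\iota^2\,(\psi_\iota^2-1)(\mu_j\Phi_u)\,
E_u\xi\otimes E_u\xi+O_j\big(K^{-1}\eps_{j-1}\big).
\end{align*}
The constant tensor $A\Id$ is divergence-free. Lemma~\ref{lem:osc}(a) with $i=j-1$
replaces each term of the last sum by a symmetric tensor that is
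$O_j(K^{-1}\eps_{j-1})$ and has the same divergence. Thus there is a symmetric
$S^{(j)}=O_j(\eps_j)$ with
\[
S^{(j-1)}+\sum_{\sigma,\xi}a_{u,\iota}^2\,X_{u,\iota}\otimes X_{u,\iota}\simeq S^{(j)} .
\]
Adding these relations for $1\le j\le n$ gives \eqref{eq:sep} with $S_u=S^{(n)}$. The
constants grow at each step, but there are only $n=3r+2$ steps, so they depend only
on $r$.
\end{proof}

\section{The Nash step}\label{sec:Nash}

\subsection{Spatially separated Mikado flows and the velocity perturbation}

Let $\cU$ be the set of those $u\in\Z$ for which $\supp\chi_u$ meets $\supp_tR_q$.
Then $\sum_{u\in\cU}\chi_u^2R_q=R_q$. For $u\in\cU$ and $\iota=(\sigma,j,\xi)$, set
\[
b_{u,\iota}=\chi_u\,a_{u,\iota}=O_j\big(\eps_{j-1}^{1/2}\big).
\]
Apply Lemma~\ref{lem:osc}(b) to this amplitude, with the phase $\Phi_u^\sigma$ and
with $(j,n)$ in place of $(i,j)$. We obtain a potential $\Omega_{u,\iota}$ and a field
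$(w_{u,\iota})_\alpha=\pa_k\pa_l(\Omega_{u,\iota})_{\alpha kl}$ such that
\begin{equation}\label{eq:block}
\Omega_{u,\iota}=O_n\big(\delta_{q+1}^{1/2}\mu_n^{-2}\big),\qquad
w_{u,\iota}=b_{u,\iota}\,\psi_\iota(\mu_n\Phi_u^\sigma)\,X_{u,\iota}
+O_n\big(\eps_{j-1}^{1/2}K^{j-n}\big).
\end{equation}
These fields, and the errors attached to them below, vanish for
$t\notin\supp\chi_u$, so they extend smoothly by zero outside $J_u$. At any time at
most two values of $u$ contribute. Hence
\begin{equation}\label{eq:w}
w:=\sum_{u\in\cU}\sum_{\iota\in\sI}w_{u,\iota}=O_n\big(\delta_{q+1}^{1/2}\big),
\qquad \Div w=0 .
\end{equation}

\begin{lem}\label{lem:disjoint}
The fields $w_{u,\iota}$ have pairwise disjoint supports.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:osc}(b) and \eqref{eq:amp}, each point of $\supp w_{u,\iota}$
satisfies
\[
|t/\tau-u|\le\tfrac34,\qquad Y_u\in\cA^\sigma,\qquad
\mu_n\Phi_u^\sigma\in\supp g_\iota .
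\]
Suppose that a point lies in the supports of $w_{u,\iota}$ and $w_{u',\iota'}$, where
$u\le u'$, and let $\sigma,\sigma'$ be the signs of $\iota,\iota'$. The first
condition gives $u'\le u+1$.

If $u'=u+1$, then $t/\tau-u\ge\frac14$ and $t/\tau-u'\le-\frac14$. As $\cA^+$ and
$\cA^-$ are disjoint, Lemma~\ref{lem:cutoffs}(b) forces $\sigma=+$ and $\sigma'=-$.
Then $\iota\ne\iota'$, while $\Phi_u^\sigma=\Phi_{u+1}=\Phi_{u'}^{\sigma'}$. This
contradicts $\supp g_\iota\cap\supp g_{\iota'}=\varnothing$.

If $u'=u$, then $\sigma=\sigma'$, again because $\cA^+$ and $\cA^-$ are disjoint. The
two phases coincide, so $\supp g_\iota$ meets $\supp g_{\iota'}$, and $\iota=\iota'$.
\end{proof}

\subsection{The new Reynolds stress}

We first treat the self-interaction of $w_{u,\iota}$. Since
$\eps_{j-1}K^{j-n}=\delta_{q+1}K^{1-n}$ for every $j$, \eqref{eq:block} gives
\[
w_{u,\iota}\otimes w_{u,\iota}
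=b_{u,\iota}^2\,X_{u,\iota}\otimes X_{u,\iota}
+b_{u,\iota}^2\,(\psi_\iota^2-1)(\mu_n\Phi_u^\sigma)\,X_{u,\iota}\otimes X_{u,\iota}
+O_n\big(\delta_{q+1}K^{1-n}\big).
\]
Apply Lemma~\ref{lem:osc}(a) to the middle term, again with the phase $\Phi_u^\sigma$
and with $(j,n)$ in place of $(i,j)$. This yields a symmetric tensor
$R^{\mathrm{osc}}_{u,\iota}$, supported in $\supp b_{u,\iota}$, such that
\begin{equation}\label{eq:Rosc}
w_{u,\iota}\otimes w_{u,\iota}\simeq
\chi_u^2\,a_{u,\iota}^2\,X_{u,\iota}\otimes X_{u,\iota}+R^{\mathrm{osc}}_{u,\iota},
\qquad R^{\mathrm{osc}}_{u,\iota}=O_n\big(\delta_{q+1}K^{1-n}\big).
\end{equation}
Next, let $R^{\mathrm{trans}}_{u,\iota}$ be the tensor that Lemma~\ref{lem:lin}
associates with $\Omega_{u,\iota}$. By \eqref{eq:block} and \eqref{eq:param},
\begin{equation}\label{eq:Rtrans}
R^{\mathrm{trans}}_{u,\iota}=O_n\big(\delta_{q+1}^{1/2}(\tau\mu_n)^{-1}\big),\qquad
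\delta_{q+1}^{1/2}(\tau\mu_n)^{-1}=\delta_{q+1}^{1/2}\delta_q^{1/2}K^{1-n}
=\delta_{q+1}K^{r+1-n}.
\end{equation}
Define
\begin{equation}\label{eq:new}
v_{q+1}=v+w,\qquad
R_{q+1}=\sum_{u\in\cU}\Big(\chi_u^2S_u
+\sum_{\iota\in\sI}\big(R^{\mathrm{osc}}_{u,\iota}+R^{\mathrm{trans}}_{u,\iota}\big)\Big).
\end{equation}

\begin{prop}\label{prop:Nash}
The pair \eqref{eq:new} is a smooth solution of \eqref{eq:ER}, and
$R_{q+1}=O_n(K^{-1}\delta_{q+2})$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:disjoint}, $w\otimes w=\sum_{u,\iota}w_{u,\iota}\otimes w_{u,\iota}$.
Hence \eqref{eq:Rosc} and \eqref{eq:sep} give
\[
R_q+w\otimes w\simeq
\sum_{u}\chi_u^2\Big(R_q+\sum_\iota a_{u,\iota}^2X_{u,\iota}\otimes X_{u,\iota}\Big)
+\sum_{u,\iota}R^{\mathrm{osc}}_{u,\iota}
\simeq\sum_u\chi_u^2S_u+\sum_{u,\iota}R^{\mathrm{osc}}_{u,\iota}.
\]
Together with \eqref{eq:ER} at stage $q$ and Lemma~\ref{lem:lin}, this shows that
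\[
\pa_tv_{q+1}+\Div(v_{q+1}\otimes v_{q+1})
=\Div(R_q+w\otimes w)+\pa_tw+\Div(v\otimes w+w\otimes v)=\Div R_{q+1}.
\]
The three kinds of terms in $R_{q+1}$ have sizes $\delta_{q+1}K^{-n}$,
$\delta_{q+1}K^{1-n}$ and $\delta_{q+1}K^{r+1-n}$. As $n=3r+2$, the largest of these
equals $\delta_{q+1}K^{-2r-1}=K^{-1}\delta_{q+2}$.
\end{proof}

\section{Proof of the main iterative proposition}\label{sec:close}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
Take $(v_{q+1},R_{q+1})$ from \eqref{eq:new}. The bound \eqref{eq:inc} follows from
\eqref{eq:w}, since $\mu_n$ and $\tau^{-1}$ are at most $\lambda_{q+1}$. The time
supports of $w$ and $R_{q+1}$ lie in $\bigcup_{u\in\cU}\supp\chi_u$. Each set in this
union has diameter at most $\frac32\tau$ and meets $\supp_tR_q$, which proves the
support statement.

It remains to check \eqref{eq:ind} at stage $q+1$. We work with the scales
\[
\mu=\mu_n,\qquad \nu=\mu_n\delta_{q+1}^{1/2}=K^{n-r-1}\tau^{-1}\ge\tau^{-1},
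\]
and at first with the old velocity $v$. By \eqref{eq:w} and
Proposition~\ref{prop:Nash},
\begin{equation}\label{eq:c1}
w=O_{\mu,\nu}\big(\delta_{q+1}^{1/2}\big),\qquad
R_{q+1}=O_{\mu,\nu}\big(K^{-1}\delta_{q+2}\big).
\end{equation}
By \eqref{eq:ind}, $\nabla v=O_{\mu,\nu}(\lambda_q\delta_q^{1/2})$ and
$D_tv=O_{\mu,\nu}(\lambda_q\delta_q)$. Moreover,
\[
\mu^{-1}\lambda_q\delta_q^{1/2}=K^{r-n}\delta_{q+1}^{1/2}\le\delta_{q+1}^{1/2},\qquad
\nu^{-1}\lambda_q\delta_q=K^{2r-n}\delta_{q+1}^{1/2}\le\delta_{q+1}^{1/2}.
\]
Since $D_{t,q+1}=D_t+w\cdot\nabla$, these bounds and \eqref{eq:c1} give
\begin{equation}\label{eq:c2}
\mu^{-1}\nabla v_{q+1}=O_{\mu,\nu}\big(\delta_{q+1}^{1/2}\big),\qquad
\nu^{-1}D_{t,q+1}v_{q+1}=O_{\mu,\nu}\big(\delta_{q+1}^{1/2}\big).
\end{equation}
As $\delta_{q+1}^{1/2}=\nu/\mu$, Lemma~\ref{lem:calc}(iv) shows that \eqref{eq:c1} and
\eqref{eq:c2} also hold with respect to the new velocity $v_{q+1}$.

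The scales at stage $q+1$ are $\lambda_{q+1}=K\mu$ and
$\lambda_{q+1}\delta_{q+1}^{1/2}=K\nu$. Each derivative in $[\,\cdot\,]_{N,q+1}$
therefore gains a factor $K^{-1}$, and we conclude that
\[
[v_{q+1}]_{N,q+1}\le\Big(\frac CK\Big)^N(N-1)!^2\,\delta_{q+1}^{1/2}\quad(N\ge1),\qquad
[R_{q+1}]_{N,q+1}\le\Big(\frac CK\Big)^{N+1}N!^2\,\delta_{q+2}\quad(N\ge0).
\]
Here $C$ depends only on $r$. It suffices to take $K_0\ge C$ large enough for
Lemma~\ref{lem:phase} to apply.
\end{proof}

\appendix

\section{Gevrey estimates for material derivatives}\label{app}

The arguments below are the usual ones for Gevrey classes. They use only that the
$Z_k$ are derivations, and not that they commute.

\begin{proof}[Proof of Lemma~\ref{lem:calc}]
We argue componentwise, with one constant $C$ for all the hypotheses.

(i) We have $[Z_kf]_N\le[f]_{N+1}$ and $(N+1)!^2\le4^NN!^2$. Enlarging $\mu$ or $\nu$
can only decrease $[f]_N$.

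(ii) The Leibniz rule gives
\[
[fg]_N\le\sum_{i=0}^N\binom Ni[f]_i[g]_{N-i}\le(N+1)\,C^{N+2}N!^2AB .
\]

(iii) By hypothesis $[\varphi]_i\le C^ii!^2$ for $i\ge1$, and the case $N=0$ is clear.
For $N\ge1$, the chain rule writes $Z_{k_1}\cdots Z_{k_N}F(\varphi)$ as a sum over the
partitions of $\{1,\dots,N\}$. A partition into $L$ blocks contributes
$\nabla^LF(\varphi)$ evaluated on $L$ derivatives of $\varphi$, whose orders are the
sizes $N_1,\dots,N_L\ge1$ of the blocks. Counting partitions, we obtain
\[
[F(\varphi)]_N\le\sum_{L=1}^Nd^LC^{L+1}L!^2\,\frac{N!}{L!}
\sum_{N_1+\dots+N_L=N}\ \prod_{i=1}^L\frac{C^{N_i}N_i!^2}{N_i!}.
\]
Now $L!\,N_1!\cdots N_L!\le N!$. Indeed, equality holds when all $N_i=1$, and raising
one $N_i$ by one multiplies the left side by $N_i+1\le N+1$. There are $2^{N-1}$
tuples $(N_1,\dots,N_L)$ in all, so $[F(\varphi)]_N\le C(2dC^2)^NN!^2$.

(iv) The vector fields for the velocity $v+w$ are
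$Z_0'=Z_0+\sum_{k=1}^3(\mu w_k/\nu)Z_k$ and $Z_k'=Z_k$ for $k\ge1$. Thus
$Z_k'=\sum_{l=0}^3c_{kl}Z_l$ with $[c_{kl}]_N\le C^{N+1}N!^2$. We claim that every $g$
obtained from $f$ by applying $L$ of the fields $Z_k'$ satisfies
\begin{equation}\label{eq:claim}
[g]_N\le AC\,(16C^2)^L(2C)^N(N+L)!^2\qquad\text{for all }N\ge0,
\end{equation}
where $[\,\cdot\,]_N$ still refers to the $Z_k$. This is true for $L=0$. Assume it
for $g$. The Leibniz rule and the inequality
$\binom Ni\,i!^2(N+L+1-i)!^2\le(N+L+1)!^2$ give
\begin{align*}
[Z_k'g]_N&\le4\sum_{i=0}^N\binom NiC^{i+1}i!^2\,[g]_{N+1-i}\\
&\le AC\,(16C^2)^L\cdot8C^2(2C)^N(N+L+1)!^2\sum_{i=0}^N2^{-i}.
\end{align*}
The last sum is less than $2$, which proves \eqref{eq:claim} for $L+1$. The case $N=0$
of \eqref{eq:claim} is the assertion.
\end{proof}

\end{document}
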